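\documentclass{llncs}
\usepackage{amsmath,amssymb}
\usepackage{a4wide}

\newcommand{\eps}{\varepsilon}
\newcommand{\MST}{\mathit{MST}}
\newcommand{\SMT}{\mathit{SMT}}
\newcommand{\etal}{\emph{et~al.}}
\let\doendproof\endproof
\renewcommand\endproof{~\hfill$\square$\doendproof}
\renewcommand{\paragraph}[1]{\medskip\noindent\textbf{#1.}}

\title{The Euclidean Plane Has the Best Steiner Ratio\\ of All Normed Planes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}

\begin{document}
\maketitle

\begin{abstract}
The \emph{Steiner ratio} of a normed plane is the infimum, over all finite point sets, of the length of a Steiner minimal tree divided by the length of a minimum spanning tree. We prove that it is at most $\sqrt3/2$ in every normed plane, and strictly smaller unless the unit circle is an ellipse. This settles a conjecture of Cieslik and of Du, Gao, Graham, Liu, and Wan from the early 1990s, together with its equality case.

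We also bound the Steiner ratio of every normed plane from both sides by altitudes of equilateral triangles. The bounds coincide in all Radon planes and in all planes with sixfold rotational symmetry. This gives the exact ratio of these planes, among them the Euclidean plane and the planes with $k$ uniform orientations where $k$ is odd or a multiple of three.
\end{abstract}

\section{Introduction}

Sparse set visualizations such as LineSets~\cite{alper} and Kelp Diagrams~\cite{kelp} show a set by a thin network through its elements, and a short network saves ink. Hurtado \etal~\cite{hurtado} studied the shortest such networks for two overlapping sets. They gave a fast algorithm whose approximation factor depends only on how much longer a minimum spanning tree can be than a Steiner minimal tree. In a schematic drawing, where edges follow a few prescribed directions, length is measured by a non-Euclidean norm. It is then natural to ask how this loss depends on the norm, and for which norm it is smallest. These are old questions in the theory of Steiner trees. We answer the second one, and we answer the first for two large classes of norms.

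\paragraph{Problem statement}
Let $X=(\mathbb R^2,\|\cdot\|)$ be a normed plane. For a finite set $P\subset X$, let $\MST(P)$ be the length of a minimum spanning tree of $P$. Let $\SMT(P)$ be the length of a shortest tree that connects $P$ and may use additional nodes. The \emph{Steiner ratio} of $X$ is
\[
\sigma=\sigma(X)=\inf_{|P|\ge2}\ \SMT(P)/\MST(P).
\]
It always lies in $[\frac12,1]$. The quantity called $\rho$ in~\cite{hurtado} is $1/\sigma$. Cieslik~\cite{cieslik} and Du \etal~\cite{dgglw} conjectured that $2/3\le\sigma(X)\le\sqrt3/2$ for every $X$. Du \etal\ also conjectured that the upper bound is attained exactly when the unit circle is an ellipse.

\paragraph{Results and organization}
In Section~\ref{sec:properties} we construct short trees on subsets of triangular lattices. In Section~\ref{sec:upper} we combine these trees on two lattices to prove our main result, Theorem~\ref{thm:main}: every normed plane has $\sigma\le\sqrt3/2$, and the inequality is strict unless the plane is Euclidean.

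Section~\ref{sec:exact} is about exact values. We show that $\sigma$ is at most the largest altitude of any equilateral triangle of side one, and at least the smallest altitude that occurs in such a triangle. This determines $\sigma$ for Radon planes and for planes with sixfold symmetry. The lower bound is proved in the appendix and is not used for Theorem~\ref{thm:main}. Its Euclidean case is the Gilbert--Pollak conjecture, which shows that Theorem~\ref{thm:main} is sharp. Section~\ref{sec:approx} returns to colored spanning graphs, and Section~\ref{sec:extensions} treats higher dimensions and lists what remains open.

\paragraph{Related work}
The best previous upper bound for all normed planes is $\sigma<0.8686$, by Du \etal~\cite{dgglw}. Gao, Du, and Graham~\cite{gdg} proved the lower half of the conjecture, $\sigma\ge2/3$, which is attained by the rectilinear plane (Hwang~\cite{hwang}). Lee and Shen~\cite{leeshen} studied the plane with $k$ uniform orientations, whose unit circle is a regular $2k$-gon. They reported the values $\frac{\sqrt3}2\cos\frac{\pi}{2k}$ for $k\equiv3\pmod 6$ and $\frac{\sqrt3}2$ for $k\equiv0\pmod 6$. The second value would refute the conjectured equality case. Corollary~\ref{cor:orient} confirms the first value and corrects the second.

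Gilbert and Pollak~\cite{gp} conjectured that the Euclidean plane has $\sigma=\sqrt3/2$. The proof by Du and Hwang~\cite{duhwang} has gaps in the continuity and monotonicity of its ``characteristic area'' (see Innami \etal~\cite{innami} and Ivanov and Tuzhilin~\cite{it}). The lower bound $0.824$ of Chung and Graham~\cite{cg} was recently raised to $0.8559$ by Ke \etal~\cite{ke}.

Several of our tools have earlier sources. Euclidean Steiner trees on zigzags, like those of Lemma~\ref{lem:zigzag}, were studied by Du, Hwang, and Weng~\cite{dhw}. The appendix follows the minimax strategy of Du and Hwang~\cite{duhwang}, which deforms a Steiner tree with fixed edge directions until the spanning tree edges form an equilateral triangulation. Self-overlapping polygons also appear in that line of work, see~\cite{it}. We do not tie the polygon to the tree. Instead we let the tree connect any subset of the polygon's vertices, and compare it with bottleneck distances, a standard tool in Steiner tree approximation~\cite{zel}. The last step of the argument is a calibration in the spirit of~\cite{lm,cdv}.

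\section{Properties of lattice trees}\label{sec:properties}

A \emph{unit triple} consists of three unit vectors $e_1,e_2,e_3$ with sum zero. Indices of triples are taken modulo~$3$. A unit triple spans the plane, and it gives the sides $e_i=p_{i-1}-p_{i+1}$ of a \emph{unit triangle} $p_1p_2p_3$. The \emph{altitude} $h_i$ is the distance, in the norm, from $p_i$ to the opposite side. It is also the distance to the line through that side, because the distance from $p_i$ is convex along the line and equal at the two corners.

If two norms agree up to a factor $1\pm\eps$, then their Steiner ratios agree up to a factor $1\pm O(\eps)$. We use this continuity throughout.

\begin{lemma}\label{lem:lattice}
If a connected network of length $L$ contains $n$ points of the lattice generated by a unit triple, then $(n-1)\sigma\le L$.
\end{lemma}
\begin{proof}
Every nonzero lattice vector has the form $\alpha u+\beta v$, where $u,v$ are adjacent corners of the hexagon $\{\pm e_i\}$ and $\alpha\ge1$, $\beta\ge0$. Since $\|v-u\|=1$, we have $\|\alpha u+\beta v\|=\|(\alpha+\beta)u+\beta(v-u)\|\ge\alpha\ge1$. So every spanning tree of the $n$ points has length at least $n-1$.
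\end{proof}

\begin{lemma}\label{lem:rhombus}
Every altitude $h_i$ of a unit triangle satisfies $3\sigma\le1+2h_i$.
\end{lemma}
\begin{proof}
Take the side opposite to $p_i$, a shortest segment from $p_i$ to that side, and the reflection of this segment in the midpoint of the side. This network contains four lattice points.
\end{proof}

The next two constructions use arbitrarily many points.

\begin{lemma}\label{lem:zigzag}
Let $\|u\|=\|v\|=\|v-u\|=1$, let $m\ge1$ be an integer, and let $z\in X$. Then
\[
(2m+1)\sigma\le\|z\|+\|mu-z\|+\|(m+1)v-z\|.
\]
\end{lemma}
\begin{proof}
Start at the origin and take $2m+1$ steps, alternately $v-\frac z{m+1}$ and $-(u-\frac zm)$. This path has length $\|(m+1)v-z\|+\|mu-z\|$ and ends at $v+m(v-u)$. Its interior corners are
\[
v+(i-1)(v-u)-\frac{m+1-i}{m(m+1)}\,z\qquad\text{and}\qquad i(v-u)+\frac{i}{m(m+1)}\,z\qquad(1\le i\le m).
\]
Join them to the lattice points $v+(i-1)(v-u)$ and $i(v-u)$, respectively. These segments have total length $\|z\|$, and the network contains $2m+2$ lattice points.
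\end{proof}

\begin{lemma}\label{lem:snake}
Let $z$ be a point of a unit triangle $p_1p_2p_3$, with barycentric coordinates $\beta_1,\beta_2,\beta_3$. Then
\[
2\sigma\le\|z-p_1\|+\|z-p_2\|+(1-\beta_3)h_3.
\]
\end{lemma}
\begin{proof}
By continuity we may assume that $z$ is an interior point. Put $p_1=0$ and $u=p_2$. Let $w$ be a vector of length $h_3$ from a point of the side $p_1p_2$ to $p_3$, and use coordinates with $u=(1,0)$ and $w=(0,1)$. The lattice points lie in horizontal rows at integer heights, and $z=(\theta,\beta_3)$ with $0<\theta<1$.

For a lattice point $c$, let $Q_c$ be the parallelogram with corners $c$, $c+z$, $c+u$, and $c+u-z$. It lies in the two lattice triangles that have the side $[c,c+u]$, so the parallelograms have disjoint interiors. Those of any one row meet every vertical line. On each vertical line they lie weakly below those of the next row.

Let $y$ be a point on the lower boundary of $Q_c$. There is a path from $c$ to $c+u$ of length $\ell=\|z\|+\|u-z\|$ that passes through $y$ and through a point $y'$ of the upper boundary that is higher than $y$ by exactly $\beta_3$:
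\begin{itemize}
\item if $y=c+t(u-z)$ with $0\le t\le1$, put $y'=y+z$ and take the path $c,y,y',c+u$;
\item if $y=c+u-tz$ with $0\le t\le1$, put $y'=c+(1-t)z$ and take the path $c,y',y,c+u$.
\end{itemize}
Start with $y=c=0$ and draw this path. From $y'$ go vertically up to the lower boundary of a parallelogram in the next row, and repeat from the point reached. After $K$ paths we have a connected network with $2K$ lattice points. The last point $y'$ has height at most $K$, and the steps from $y$ to $y'$ account for $K\beta_3$ of it. So the vertical segments have total length at most $K(1-\beta_3)h_3$. Lemma~\ref{lem:lattice} gives $(2K-1)\sigma\le K(\ell+(1-\beta_3)h_3)$, and we let $K\to\infty$.
\end{proof}

Finally, we describe all unit triples of a strictly convex plane. The \emph{monotonicity lemma} (see~\cite{msw}) states that in such a plane $\|x-y\|$ increases strictly as $y$ moves along the unit circle from $x$ to $-x$. So for each unit vector $x$ there is a unique unit vector $Rx$ with $\|Rx-x\|=1$ and $\det(x,Rx)>0$. Uniqueness implies that $R$ is continuous and that $R^2x=Rx-x$. Hence $R^3x=-x$. Thus $R$ is a homeomorphism of the unit circle without fixed points, and so it preserves orientation. The unit triples, labeled counterclockwise, are the triples $(x,R^2x,R^4x)$.

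\section{General-case upper bound}\label{sec:upper}

We build trees on two lattices, each with edges parallel to the sides of the other's unit triangle. When we multiply the two resulting bounds, the norm cancels.

\subsection{Pairs of lattices}

Let $(e_1,e_2,e_3)$ be a unit triple. For positive reals $m_1,m_2,m_3$ define
\begin{equation}\label{eq:a}
a_i=m_{i+1}e_{i+1}-(m_{i-1}+1)e_{i-1}.
\end{equation}
These vectors sum to zero. We call $(m_1,m_2,m_3)$ \emph{balanced} if $a_1,a_2,a_3$ have the same norm $\lambda$. In that case $(a_i/\lambda)$ is a second unit triple. Put
\[
M_i=m_i+\tfrac12,\qquad s=M_1+M_2+M_3,\qquad D=M_1M_2+M_2M_3+M_3M_1+\tfrac14.
\]
Note that $D=m_2m_3+(m_1+1)(m_3+1)+(m_1+1)m_2$. Substituting~\eqref{eq:a} gives the inverse relation
\begin{equation}\label{eq:e}
De_i=m_{i-1}a_{i-1}-(m_{i+1}+1)a_{i+1}.
\end{equation}
After exchanging the labels $1$ and $2$, this has the same form as~\eqref{eq:a}. So we may \emph{exchange the two triples}, which swaps $m_1$ with $m_2$ and replaces $\lambda$ by $D/\lambda$.

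\begin{lemma}\label{lem:product}
Let $(m_1,m_2,m_3)$ be balanced. Then for $i\ne j$,
\begin{equation}\label{eq:prod1}
\Big(\frac{3\sigma-1}2\Big)^2(M_i+M_j)^2\le D.
\end{equation}
If moreover $m_3$ is an integer and $\delta=|m_1-m_2|$, then
\begin{equation}\label{eq:prod2}
4\sigma^2D\le\Big(s+\frac{1-2\delta}{4M_3}\Big)\Big(s+\frac{1-\delta}{2(M_1+M_2)}\Big).
\end{equation}
\end{lemma}
\begin{proof}
We have $a_i=m_{i+1}(p_i-p_{i-1})+(m_{i-1}+1)(p_i-p_{i+1})$. So $a_i/(M_{i+1}+M_{i-1})$ leads from a point of the opposite side to $p_i$, and
\begin{equation}\label{eq:h}
h_i\le\lambda/(M_{i+1}+M_{i-1}).
\end{equation}
By Lemma~\ref{lem:rhombus}, the positive number $\frac{3\sigma-1}2(M_i+M_j)$ is at most $\lambda$. Exchanging the triples shows that it is also at most $D/\lambda$. This proves~\eqref{eq:prod1}.

Next apply Lemma~\ref{lem:zigzag} with $m=m_3$, $u=e_2$, $v=-e_1$, and $z=-m(m+1)a_3/D$. By~\eqref{eq:e},
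\[
mu-z=mm_1a_1/D\qquad\text{and}\qquad(m+1)v-z=(m+1)(m_2+1)a_2/D.
\]
Since $2m+1=2M_3$, we get
\begin{equation}\label{eq:zig}
2\sigma\le\frac\lambda D\cdot\frac{m(m+1)+mm_1+(m+1)(m_2+1)}{M_3}
=\frac\lambda D\Big(s+\frac{1-2(m_1-m_2)}{4M_3}\Big).
\end{equation}

Now place the triangle at $p_1=0$, $p_2=e_3$, $p_3=-e_2$, and apply Lemma~\ref{lem:snake} to $z=-(m_1+1)a_1/D$. This point has the positive barycentric coordinates
\[
(\beta_1,\beta_2,\beta_3)=\big(m_2m_3,\ (m_1+1)(m_3+1),\ (m_1+1)m_2\big)/D,
\]
and $p_2-z=m_2a_2/D$ by~\eqref{eq:e}. With~\eqref{eq:h} we get
\begin{equation}\label{eq:snake}
2\sigma\le\frac\lambda D\Big(m_1+1+m_2+m_3+\frac{m_1+1}{m_1+m_2+1}\Big)
=\frac\lambda D\Big(s+\frac{1+(m_1-m_2)}{2(M_1+M_2)}\Big).
\end{equation}
Inequality~\eqref{eq:prod2} does not change when the triples are exchanged, so we may assume $m_1\ge m_2$. It is then the product of~\eqref{eq:zig} for the first triple and~\eqref{eq:snake} for the second.
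\end{proof}

The \emph{spread} of $(m_1,m_2,m_3)$ is $\max m_i-\min m_i$. In the Euclidean plane every balanced choice has spread zero. We show that a moderate spread forces a small Steiner ratio. For an integer $N\ge3$ put
\[
\eps_N=\frac1{120(N+3)^2}.
\]

\begin{lemma}\label{lem:window}
Let $(m_1,m_2,m_3)$ be balanced, with spread $\delta\ge\frac12$ and with an integer $N\ge3$ as its median. If $\delta\le\frac32$ or $N=3$, then $\sigma^2\le\frac34-\eps_N$.
\end{lemma}
\begin{proof}
Relabel cyclically so that $m_3=N$, and put $M=N+\frac12$. Write $\{M_1,M_2\}=\{M+\alpha,M-\beta\}$ with $\alpha,\beta\ge0$. Then $\delta=\alpha+\beta$, and $\tau=\alpha-\beta$ satisfies $|\tau|\le\delta$. We have
\[
s=3M+\tau,\qquad M_1+M_2=2M+\tau,\qquad s^2-3D=\frac{3\delta^2+\tau^2-3}4.
\]
Expanding~\eqref{eq:prod2} gives $4\sigma^2D\le3D+E$, where
\[
E=\frac{3\delta^2+\tau^2-9\delta+3}4-c\tau+\frac{(\delta-\frac12)(\delta-1)}{4M(2M+\tau)},
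\qquad c=\frac{\delta-\frac12}{2M}-\frac{\delta-1}{4(2M+\tau)}.
\]
It suffices to show that $\delta\le2$ and $E\le-\frac1{10}$. Indeed, then $D\le3(N+3)^2$ and $\sigma^2\le\frac34-\frac1{40D}\le\frac34-\eps_N$.

\begin{description}
\item[Case $\delta\le\frac32$.] Here $M\ge\frac72$ and $2M+\tau\ge\frac{11}2$. So $|c|\le\frac17(\delta-\frac12)+\frac1{44}$, and
\[
E\le\delta^2-\frac{9\delta}4+\frac34+\frac{\delta(\delta-\frac12)}7+\frac\delta{44}+\frac1{154}.
\]
The right side is convex in $\delta$, and it is below $-\frac1{10}$ at both $\delta=\frac12$ and $\delta=\frac32$.

\item[Case $\delta>\frac32$ and $N=3$.] We may assume $\sigma^2>\frac34-\eps_3$. Then $\sigma>0.8658$, and so $(\frac{3\sigma-1}2)^2>\frac7{11}$. Since $D=37+7\alpha-7\beta-\alpha\beta$, inequality~\eqref{eq:prod1} gives $(7+\alpha)^2\le\frac{11}7(37+7\alpha-7\beta)$, that is,
\[
\alpha^2+3\alpha+11\beta\le\tfrac{64}7.
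\]
In particular $\alpha<2$ and $\beta<1$. Hence $\delta^2+3\delta=\alpha^2+3\alpha+\beta(2\alpha+\beta+3)\le\frac{64}7$, which gives $\delta<1.9$. Also $\tau\ge0$, since otherwise $\beta>\frac34$ and $3\alpha+11\beta=3\delta+8\beta>10$. Therefore $c\ge\frac17(\delta-\frac12)-\frac1{28}(\delta-1)\ge\frac18$. On $[0,\delta]$ the function $\tau^2/4-\tau/8$ is largest at $\tau=\delta$, so
\[
E\le\delta^2-\frac{19\delta}8+\frac34+\frac1{70}.
\]
This is convex, and it is below $-\frac1{10}$ at both $\delta=1.5$ and $\delta=1.9$.
\end{description}
In both cases the lemma follows.
\end{proof}

\subsection{Rotating the second lattice}

We keep the first triple fixed and rotate the second. As the median passes through the integers, the spread cannot jump over the interval excluded by Lemma~\ref{lem:window}.

\begin{lemma}\label{lem:diagonals}
Let $X$ be strictly convex, and suppose that $\sigma^2>\frac34-\eps_N$ for an integer $N\ge3$. Then for every unit triple the three numbers $\|e_{i+1}-e_{i-1}\|$ differ by at most $4/N$.
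\end{lemma}
\begin{proof}
Label the triple counterclockwise. Let $x_1$ move along the open arc of the unit circle from $-e_3$ to $e_2$, and put $x_2=R^2x_1$ and $x_3=R^4x_1$. Then $x_i$ moves along the open arc from $-e_{i-1}$ to $e_{i+1}$. So $x_i$ is a positive multiple of $t_{i+1}e_{i+1}-e_{i-1}$, where each $t_j$ increases continuously from $0$ to $\infty$. As long as $t_1t_2t_3<1$, the equations $m_j=t_j(m_{j+1}+1)$ have the solution
\[
m_j=\frac{t_j+t_jt_{j+1}+t_1t_2t_3}{1-t_1t_2t_3}.
\]
Each $m_j$ increases continuously from $0$ to $\infty$ during this part of the motion. The vectors $a_i$ of~\eqref{eq:a} are positive multiples of the $x_i$. Both triples sum to zero, so the three multipliers are equal, and $(m_1,m_2,m_3)$ is balanced.

We claim that the spread is less than $\frac12$ when the median equals $K$, for $K=3,\dots,N$. For $K=3$ this follows from Lemma~\ref{lem:window}. Suppose that $(m_j)$ has median $K<N$ and spread less than $\frac12$, and let $(m'_j)$ be the later position with median $K+1$. By Lemma~\ref{lem:window} it suffices to show that its spread $\delta'$ is at most $\frac32$.

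Put $g_j=m_{j+1}+1-m_j$, which lies in $(\frac12,\frac32)$, and define $g'_j$ likewise. Since $t_j$ has increased,
\begin{equation}\label{eq:mono}
g'_j\le\frac{m'_j}{m_j}\,g_j\qquad\text{and}\qquad g'_j\le\frac{m'_{j+1}+1}{m_{j+1}+1}\,g_j\le\frac{m'_{j+1}}{m_{j+1}}\,g_j.
\end{equation}
Relabel cyclically so that $m'_2=K+1$ lies between $m'_1$ and $m'_3$. If $m'_3\le m'_1$, then
\[
\delta'+1=g'_3\le\frac{K+1}{K-\frac12}\cdot\frac32\le\frac{12}5.
\]
If $m'_1\le m'_3$, we use the second inequality of~\eqref{eq:mono} for $j=1$ and the first for $j=2$:
\[
\delta'+2=g'_1+g'_2\le\frac{K+1}{m_2}\,(2+m_3-m_1).
\]
Let $\eta=\max(0,K-m_2)$. If $\eta>0$, then $m_1$ and $m_3$ both lie in $[K,K-\eta+\frac12]$. So in any case $m_3-m_1\le\frac12-\eta$, and
\[
\delta'+2\le(K+1)\frac{\frac52-\eta}{K-\eta}\le\frac52\cdot\frac{K+1}K\le\frac{10}3.
\]
This proves the claim. At median $N$ it gives $\|a_i-N(e_{i+1}-e_{i-1})\|\le2$. The $a_i$ have equal norms, so the lemma follows.
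\end{proof}

\begin{theorem}\label{thm:main}
Every normed plane $X$ satisfies $\sigma(X)\le\sqrt3/2$. If equality holds, then the unit circle of $X$ is an ellipse.
\end{theorem}
\begin{proof}
Suppose that $\sigma(X)\ge\sqrt3/2$, and approximate $X$ by strictly convex planes $X_1,X_2,\dots$ In each of them the unit triples $(x,R^2x,R^4x)$ form a closed curve in $\mathbb R^6$. Each of the three vectors goes once around a convex curve, so these closed curves have uniformly bounded length. Parametrize them on $[0,1]$ with constant speed. By the Arzel\`a--Ascoli theorem, a subsequence converges uniformly to a Lipschitz family $(e_1(t),e_2(t),e_3(t))$ of unit triples of $X$, in which $e_1(t)$ covers the unit circle.

For each $N$, Lemma~\ref{lem:diagonals} applies to all but finitely many of the approximating planes. So for each $t$ the three vectors $e_{i+1}-e_{i-1}$ have the same norm $\lambda$ in $X$. The centroid of the unit triangle with sides $e_i$ is at distance $\lambda/3$ from each corner, and hence $2\sigma\le\lambda$. The vectors $x_i=(e_{i+1}-e_{i-1})/\lambda$ also form a unit triple, and $x_{i+1}-x_{i-1}=-3e_i/\lambda$. The same argument gives $2\sigma\le3/\lambda$. Therefore $\sigma=\sqrt3/2$ and $\lambda=\sqrt3$.

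It remains to identify the norm. Apply Lemma~\ref{lem:snake} to the centroid of the unit triangle with sides $x_i$. This gives $\sqrt3\le\frac2{\sqrt3}+\frac23h_i$, so every altitude of this triangle is at least $\sqrt3/2$. The median onto the side $x_i$ has length exactly $\sqrt3/2$ and is parallel to $e_i$. Hence $\|e_i+rx_i\|\ge1$ for all real $r$. In other words, the linear functional $f$ with $f(e_i)=1$ and $f(x_i)=0$ has norm one.

Let $t$ be an interior point at which the family is differentiable. The function $t'\mapsto f(e_i(t'))$ has a maximum at $t$, so $\dot e_i=\omega_i(e_{i+1}-e_{i-1})$ for some $\omega_i$. Since $\sum\dot e_i=0$, the $\omega_i$ have a common value $\omega$. The matrix $A=\sum e_ie_i^{T}$ then satisfies
\[
\dot A=\omega\sum_i\big((e_{i+1}-e_{i-1})e_i^{T}+e_i(e_{i+1}-e_{i-1})^{T}\big)=0.
\]
This holds for almost every $t$, so $A$ is constant. Finally, $e_1^{T}A^{-1}e_1=\frac23$, because this expression is invariant under linear maps and has that value for a Euclidean unit triple. So the unit circle is the ellipse $x^{T}A^{-1}x=\frac23$.
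\end{proof}

\section{Radon planes and planes with sixfold symmetry}\label{sec:exact}

Let $h_*=h_*(X)$ be the smallest altitude of any unit triangle of $X$. It exists by compactness.

\begin{proposition}\label{prop:lower}
Every normed plane satisfies $\sigma\ge h_*$.
\end{proposition}

The proof uses different tools from the rest of the paper and is given in the appendix. Lemma~\ref{lem:snake} provides the counterpart.

\begin{theorem}\label{thm:altitudes}
If $h_1,h_2,h_3$ are the altitudes of any unit triangle, then $h_*\le\sigma\le\max(h_1,h_2,h_3)$. In particular, $\sigma=h_*$ if every unit triangle has three equal altitudes.
\end{theorem}
\begin{proof}
Draw shortest segments from $p_1$ and from $p_2$ to the opposite sides, and let $z$ be a common point of the two. Then $\|z-p_i\|=(1-\beta_i)h_i$ for $i=1,2$. Lemma~\ref{lem:snake} gives $2\sigma\le\sum_i(1-\beta_i)h_i\le2\max_ih_i$.
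\end{proof}

\subsection{Radon planes}

The \emph{antinorm} of $u$ is $\max_{\|w\|\le1}|\det(u,w)|$. A plane is a \emph{Radon plane} if its antinorm is a constant multiple of its norm. These are the planes in which Birkhoff orthogonality is symmetric~\cite{ms}.

\begin{corollary}\label{cor:radon}
The Steiner ratio of a Radon plane is the smallest area of a unit triangle divided by the largest area of a triangle with two sides of length one.
\end{corollary}
\begin{proof}
The altitude $h_i$ equals $|\det(e_1,e_2)|$ divided by the antinorm of $e_i$. In a Radon plane every unit vector has antinorm $\max_{\|u\|=\|w\|=1}|\det(u,w)|$. So the three altitudes are equal, and Theorem~\ref{thm:altitudes} applies.
\end{proof}

\subsection{Planes with sixfold symmetry}

Write $u_\theta=(\cos\theta,\sin\theta)$, and let $\|\cdot\|_*$ be the dual norm.

\begin{corollary}\label{cor:six}
If the norm is invariant under rotation by $60^\circ$, then
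\[
\sigma=\frac{\sqrt3}2\cdot\min_\theta\frac1{\|u_\theta\|\,\|u_{\theta+\pi/2}\|_*}.
\]
\end{corollary}
\begin{proof}
Both sides are continuous in the norm. So we may add a small multiple of the Euclidean norm and assume strict convexity. Then $R$ is the rotation by $60^\circ$, and by symmetry every unit triangle has three equal altitudes. A unit triangle with a side parallel to $u_\theta$ has Euclidean height $\frac{\sqrt3}2/\|u_\theta\|$. Dividing by $\|u_{\theta+\pi/2}\|_*$ gives its altitude.
\end{proof}

For the Euclidean norm both corollaries give $\sigma=\sqrt3/2$. So equality holds in Theorem~\ref{thm:main} if and only if the unit circle is an ellipse.

\begin{corollary}\label{cor:orient}
Let the unit circle be a regular $2k$-gon, and put $\gamma=\pi/(2k)$. Then
\[
\sigma=\frac{\sqrt3}2\cos\gamma\quad\text{if }k\equiv3\!\!\pmod6,\qquad\qquad
\sigma=\frac{\sqrt3}2\cdot\frac{\cos\gamma}{\cos^2(\gamma/2)}\quad\text{if }k\equiv0\!\!\pmod6.
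\]
For every odd $k\ge3$ the ratio is given by Corollary~\ref{cor:radon}.
\end{corollary}
\begin{proof}
Take circumradius one, and let $\phi\in[0,\gamma]$ be the angle between $u_\theta$ and the nearest side normal. Then $\|u_\theta\|=\cos\phi/\cos\gamma$. If $k$ is odd, then $\|u_{\theta+\pi/2}\|_*=\cos\phi$. So the plane is a Radon plane, and the product of the two norms is largest at $\phi=0$. If $k$ is even, then $\|u_{\theta+\pi/2}\|_*=\cos(\gamma-\phi)$, and the product is largest at $\phi=\gamma/2$.
\end{proof}

For $k=6$ we obtain $\sigma\approx0.851$. Four points already show that the value is not $\sqrt3/2$. Take a rhombus made of two equilateral triangles of Euclidean side one, and turn it so that its Euclidean Steiner tree, of length $\sqrt7$, points toward corners of the $12$-gon. The sides then have $\phi\approx4.1^\circ$, which gives a ratio of at most $\frac{\sqrt7}3\cos15^\circ/\cos\phi<0.855$.

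\section{Approximation}\label{sec:approx}

In the problem of Hurtado \etal~\cite{hurtado} the points are red, blue, or purple. One seeks a shortest graph that stays connected when all red points are deleted, and also when all blue points are deleted. Their algorithm $A$ takes a minimum spanning tree of the purple points and attaches the red points and the blue points as cheaply as possible. Their Euclidean analysis carries over to every norm, and our results evaluate it.

\begin{corollary}
In every normed plane the worst-case approximation factor of $A$ is $1+\frac1{2\sigma}$. This is at least $1+\frac1{\sqrt3}$, with equality exactly when the unit circle is an ellipse.
\end{corollary}
\begin{proof}
Split an optimal graph into the edges between purple points, the edges with a red endpoint, and the edges with a blue endpoint. Let their lengths be $L_P$, $L_R$, and $L_B$, where $L_R\le L_B$ without loss of generality. Algorithm $A$ attaches the red and blue points at cost at most $L_R+L_B$. Replace each component of the red edges by a minimum spanning tree of its purple points. This shows that the purple tree of $A$ has length at most $L_P+L_R/\sigma$, and the upper bound follows.

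For the lower bound, take any purple set $P$ and place red and blue points densely along a Steiner minimal tree of $P$. The optimum is at most $2\,\SMT(P)+o(1)$. The red forest of $A$ becomes connected after adding $|P|-1$ edges of length $o(1)$, and so does the blue forest. Hence $A$ pays at least $\MST(P)+2\,\SMT(P)-o(1)$. The last claim follows from Theorem~\ref{thm:main} and Corollary~\ref{cor:six}.
\end{proof}

\section{Extensions and Future Work}\label{sec:extensions}

\paragraph{Higher dimensions}
The Steiner ratio of a normed space is at most that of each of its two-dimensional subspaces. So $\sigma\le\sqrt3/2$ in every real normed space of dimension at least two. If equality holds, then all two-dimensional subspaces are Euclidean, and the norm comes from an inner product. In dimension three or more, joining the corners of a regular tetrahedron to its center then gives $\sigma\le\sqrt6/3<\sqrt3/2$. Hence the Euclidean plane is the only such space with $\sigma=\sqrt3/2$.

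\paragraph{Other planes}
The bounds of Theorem~\ref{thm:altitudes} need not meet. We do not determine the ratio of the octilinear plane ($k=4$) or of the $\ell_p$ planes with $p\notin\{1,2,\infty\}$. Du \etal~\cite{dgglw} also conjectured that a plane and its dual have the same Steiner ratio, which Wan, Du, and Graham~\cite{wdg} verified for sets of at most five points. Corollary~\ref{cor:six} proves this for planes with sixfold symmetry. We leave the general case open.

\small
\normalsize
\appendix
\section{Proof of Proposition~\ref{prop:lower}}

We may assume that the norm is smooth and strictly convex. Indeed, every plane $X$ is a limit of such planes $X_j$. Limits of unit triangles are unit triangles, so $\liminf h_*(X_j)\ge h_*(X)$. We write $h=h_*$, and note that $0<h\le1$. The \emph{norming functional} of a vector $x\ne0$ is the unique $f$ with $\|f\|_*=1$ and $f(x)=\|x\|$.

We first prove an inequality for polygons that may overlap themselves. We then unfold an arbitrary tree in the plane into such a polygon.

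\paragraph{Polygons}
A \emph{polygon} $\Omega$ consists of a convex $n$-gon with vertex set $V$, a triangulation of it by diagonals, and a map $p\colon V\to X$. We extend $p$ affinely to each triangle, and require that on each triangle it preserves orientation or is degenerate. The polygon is \emph{proper} if no triangle is degenerate. A single edge counts as a polygon with two vertices.

The length of a piecewise linear path in $\Omega$ is the length of its image under $p$. Let $d(x,y)$ be the least length of a path from $x$ to $y$. Then $d(x,y)\ge\|p(x)-p(y)\|$, with equality inside a triangle. Paths with at most one segment per triangle suffice. So the least length is attained, and replacing $p$ by $q$ changes it by at most $2n\max_V\|p-q\|$.

For a nonempty set $W\subseteq V$, let $S(W)$ be the least $d$-length of a tree whose nodes are points of $\Omega$ and include $W$. At most $|W|$ extra nodes are needed, so this minimum exists. The \emph{bottleneck distance} $b(u,v)$ of two vertices is the least $r$ such that they are joined by a sequence of vertices with steps of $d$-length at most $r$. The sequence may use all of $V$. Let $B(W)$ be the length of a minimum spanning tree of $W$ under $b$. Both $S(W)$ and $B(W)$ are continuous in $p$.

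Let $k_r(W)$ count the classes of the equivalence relation $b\le r$ that meet $W$. Kruskal's algorithm gives $B(W)=\int_0^\infty(k_r(W)-1)\,dr$, so $B$ is monotone in $W$. Consequently, if sets $W_j$ cover $W$ and have a connected intersection graph, then
\begin{equation}\label{eq:sub}
B(W)\le\sum_jB(W_j).
\end{equation}

\begin{lemma}\label{lem:polygon}
Every polygon and every nonempty $W\subseteq V$ satisfy $S(W)\ge hB(W)$.
\end{lemma}

Call $(\Omega,W)$ \emph{bad} if the inequality fails. A bad pair has $|W|\ge3$ and $S(W)>0$, because $b(u,v)\le S(W)$ for $u,v\in W$. Suppose that bad pairs exist, and let $n$ be the least number of vertices of one. The next four lemmas concern polygons with exactly $n$ vertices.

\begin{lemma}\label{lem:split}
Let $\Omega_1,\dots,\Omega_m$ be subpolygons of $\Omega$ with fewer than $n$ vertices each, such that consecutive ones meet in exactly one vertex and the others are disjoint. Let $d'$ be the path distance in their union $\Omega'$. If some map $r\colon\Omega\to\Omega'$ fixes $W$ and satisfies $d'(r(x),r(y))\le d(x,y)$, then $(\Omega,W)$ is not bad.
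\end{lemma}
\begin{proof}
Apply $r$ to the nodes of an optimal tree, and subdivide each edge at the shared vertices that separate its ends. This gives a connected graph of length at most $S(W)$ in which every edge lies in one $\Omega_j$. The edges in $\Omega_j$, if there are any, form a connected graph. Let $W_j$ be the set of vertices of $\Omega_j$ that it contains. By the choice of $n$, its length is at least $h$ times the value of $B(W_j)$ computed in $\Omega_j$. That value is at least the one computed in $\Omega$. Now use~\eqref{eq:sub}.
\end{proof}

\paragraph{Removing degeneracies}
An edge $uv$ is a \emph{base} of the triangle $uvw$ if $p(w)$ lies on the segment $[p(u),p(v)]$. Every degenerate triangle has a base. Let $uvw$ and $uvx$ be adjacent triangles. We allow the \emph{flip} that replaces $uv$ by $wx$ in two cases: when $uv$ is a base of $uvw$, and when the two images form a strictly convex quadrilateral.

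Such a flip yields a polygon with the same $S$ and $B$. Indeed, both before and after the flip, the image of the quadrilateral is the convex hull of the images of its corners. Moreover, a segment between the images of the two triangles meets the image of their common edge. So the distance within the quadrilateral between any two points is the distance of their images. Hence any map between the two polygons that preserves images, and is the identity outside the interior of the quadrilateral, does not increase distances.

\begin{lemma}\label{lem:proper}
If $(\Omega,W)$ is bad, then flips make $\Omega$ proper, and $p(V)$ lies in the convex hull of $p(W)$.
\end{lemma}
\begin{proof}
Flips preserve badness, so the following two observations hold after any sequence of flips.

First, no base is a side of the $n$-gon. Suppose that the side $uv$ is a base of $uvw$. Let $\Omega_1$ and $\Omega_2$ be the polygons cut off by $uw$ and $wv$, which may be single edges. Fix their points, and send each remaining point of the triangle to a point of $uw\cup wv$ with the same image. Lemma~\ref{lem:split} gives a contradiction.

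Second, no edge $uw$ has $p(u)=p(w)$. Otherwise $uv$ is a base of a triangle $uvw$ on this edge, so $uv$ is a diagonal and can be flipped. The flip keeps the edge $uw$ and lowers the degree of $u$. This cannot be repeated forever.

Among the triangulations reachable by flips, take one with the fewest degenerate triangles, and then with the least total edge length. Suppose that it has a degenerate triangle, and choose one, $uvw$, with a longest base $uv$. Let $uvx$ be the other triangle on $uv$. If $uvx$ is not degenerate, then the flip produces two nondegenerate triangles. If it is degenerate, then $uv$ is its base as well, and the flip replaces $uv$ by a shorter edge. Both cases contradict our choice, so this triangulation is proper.

Suppose now that the second claim fails. Then some $v\notin W$ is mapped to an extreme point of the convex hull of $p(V)$. Take a proper triangulation, reachable by flips, in which $v$ has least degree. Let $c_0,\dots,c_m$ be the neighbors of $v$ in order, and let $F$ be the union of the triangles at $v$. Their images have the same orientation and lie in a cone of angle less than $\pi$ with apex $p(v)$. So $p$ is injective on $F$, and we identify $F$ with its image. For $0<j<m$ the angle of $F$ at $c_j$ is at least $\pi$, since otherwise $vc_j$ could be flipped. Hence $C=c_0c_1\cdots c_m$ is a convex chain inside the triangle $vc_0c_m$.

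A path in $F$ from $c_0$ to $c_m$ meets every segment $vc_j$, so its convex hull contains $C$. In a normed plane, a closed curve is at least as long as the perimeter of any convex set in its convex hull. (This is clear for the absolute value of a linear functional, and every planar norm is an integral of those.) Closing both the path and $C$ by the segment $c_mc_0$ shows that $C$ is a shortest path in $F$.

Send each $x\in F$ to the point of $C$ whose arc length from $c_0$ equals the distance from $c_0$ to $x$ in $F$, or to $c_m$ if there is no such point. This fixes $C$ and does not increase distances. Extend the map by the identity on the polygons cut off by the edges $c_{j-1}c_j$. Lemma~\ref{lem:split} gives a contradiction.
\end{proof}

\paragraph{An extremal polygon}
Scale bad pairs so that $S(W)=1$. By Lemma~\ref{lem:proper}, $p(V)$ then has diameter at most one. There are finitely many triangulations and sets $W$. So for any $\mu_0>1/h$ the pairs with $S(W)=1$ and $B(W)\ge\mu_0$ form a compact set, up to translation. Hence $B(W)$ attains a maximum $\mu>1/h$. By scaling, $B\le\mu S$ for all polygons with $n$ vertices and all their vertex subsets.

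Among the pairs with $S(W)=1$ and $B(W)=\mu$, fix one that maximizes
\[
\Phi(p)=\sum_{u,v\in V}|p(u)-p(v)|^2,
\]
where $|\cdot|$ is the Euclidean norm. Flips do not change $\Phi$, so we may take $\Omega$ proper.

In a proper polygon, $d$ is a metric. Every point other than a vertex has a neighborhood that $p$ maps homeomorphically onto a disk or a half-disk. Call a pair $xy$ \emph{clear} if $d(x,v)+d(v,y)>d(x,y)$ for every vertex $v\notin\{x,y\}$. A shortest path for a clear pair has no vertex in its interior. By strict convexity its image is straight, so $d(x,y)=\|p(x)-p(y)\|$.

\begin{lemma}\label{lem:full}
There is an optimal tree $T$ for $W$ whose edges are clear and whose leaves are the points of $W$. Its other nodes lie in the interior of $\Omega$, and each has three edges with pairwise nonparallel images.
\end{lemma}
\begin{proof}
Take an optimal tree with as many nodes in $V$ as possible, and then with as few nodes as possible. Nodes outside $V$ have degree at least three. An edge that is not clear could be subdivided at a vertex at no cost. This would either add a node in $V$ or create a cycle, from which an edge could be removed. So all edges are clear.

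Cut $T$ at its nodes in $V$ into subtrees $T_j$, with lengths $L_j$ and leaf sets $W_j\subseteq V$. By~\eqref{eq:sub},
\[
\mu=B(W)\le\sum B(W_j)\le\mu\sum S(W_j)\le\mu\sum L_j=\mu.
\]
So $S(W_j)=L_j$ and $B(W_j)=\mu L_j$ for all $j$. If there were two subtrees, then $L_1<1$, and the map $p/L_1$ with the set $W_1$ would have larger $\Phi$. Hence all nodes in $V$ are leaves, and by optimality they are exactly the points of $W$.

Let $x$ be another node, and let $f_1,\dots,f_k$ be the norming functionals of the directions in which its edges leave. We claim that $\|f_i+f_j\|_*\le1$ for $i\ne j$. Otherwise choose a unit vector $w$ with $(f_i+f_j)(w)>1$. Reattach short initial pieces of the two edges to $p(x)+\eps w$, and join this point to $p(x)$. For small $\eps$ this shortens the tree. If $x$ lies on a side and the new point is outside the half-disk, project it onto the side along the kernel of the side's norming functional. This projection does not increase its distance to any point of the half-disk. The claim follows.

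The dual norm is strictly convex, so it has a map $R$ as in Section~\ref{sec:properties}. By the monotonicity lemma, the claim says that $f_j$ lies on the arc from $R^2f_i$ to $R^4f_i$. So, in counterclockwise order, each functional is at least $R^2$ ahead of the previous one. Since $R$ preserves order and $R^6$ is one full turn, we get $k=3$, and the functionals are $f,R^2f,R^4f$. These alternate with their negatives around the circle. The map from directions to norming functionals is an odd homeomorphism of circles, so the three directions alternate with their negatives as well. They are therefore pairwise nonparallel and lie in no closed half-plane. In particular, $x$ is not on a side.
\end{proof}

Let $\Gamma$ be the set of pairs $uv$ of distinct vertices with $d(u,v)=b(u,v)$. These pairs are clear, and every positive value of $b$ is the length of one of them. Draw each pair as a shortest path, using the side $uv$ if there is one.

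\begin{lemma}\label{lem:equilateral}
All pairs in $\Gamma$ have the same length, and their paths cut $\Omega$ into $n-2$ regions, each bounded by three paths.
\end{lemma}
\begin{proof}
Suppose that the paths of two different pairs $uv$ and $u'v'$ share a point $o$ that is not a vertex. Their images are not parallel, since otherwise the paths would coincide in both directions until they reach a vertex. Let $ou$ be the shortest of the four parts. Cutting the corner at $o$ gives $d(u,u')<d(u',v')$ and $d(u,v')<d(u',v')$, which contradicts $u'v'\in\Gamma$. So the paths meet only at vertices. It follows that $|\Gamma|\le2n-3$, and that in case of equality the paths triangulate $\Omega$.

Let $r_1<\dots<r_g$ be the lengths that occur in $\Gamma$. We must show that $|\Gamma|=2n-3$ and $g=1$. Suppose not, so that $|\Gamma|-g+1<2n-3$.

Assign a velocity $\xi_x\in X$ to each vertex of $\Omega$ and to each of the $|W|-2$ inner nodes of $T$. Require that $\xi$ vanishes at one fixed vertex, and that $\xi_x-\xi_y$ is parallel to $p(x)-p(y)$ for each of the $2|W|-3$ edges $xy$ of $T$. These assignments form a vector space of dimension at least
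\[
2(n+|W|-2)-2-(2|W|-3)=2n-3.
\]
For small $|t|$, the length of $T$ at the positions $p(x)+t\xi_x$ is an affine function of $t$. We require it to be constant, which is one linear condition on $\xi$. For $uv\in\Gamma$, let $f_{uv}$ be the norming functional of $p(u)-p(v)$. We also require that $f_{uv}(\xi_u-\xi_v)$ has the same value $\nu_i$ for all pairs of length $r_i$. These are $|\Gamma|-g$ further linear conditions. So there is a nonzero solution $\xi$.

This solution does not vanish on all of $V$. Indeed, if $\xi$ vanishes at two neighbors of an inner node, then it vanishes at that node, because the two edges are not parallel. So vanishing on $W$ would spread to all nodes. Hence $\xi$ is not constant on $V$.

For small $|t|$, the map $q=p+t\xi$ on $V$ defines a proper polygon with the same triangulation. We mark its quantities by the subscript $t$. Each inner node $x$ is an interior point of $\Omega$, so there is a point $x_t$, tending to $x$ as $t\to0$, with $q(x_t)=p(x)+t\xi_x$. The edges of $T$ remain clear by continuity, so their lengths are the distances of the images. Therefore $S_t(W)\le1$.

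If $b(u,v)=r_i$, then $d_t(u,v)\ge r_i+t\nu_i$. For $uv\in\Gamma$ this follows from $d_t(u,v)\ge f_{uv}(q(u)-q(v))$. For the other pairs it follows from $d(u,v)>r_i$ by continuity. The numbers $r_i+t\nu_i$ are positive and in the same order as the $r_i$, and every sequence from $u$ to $v$ has a step with $b\ge b(u,v)$. So $b_t(u,v)\ge r_i+t\nu_i$ as well. Replacing each $r_i$ by $r_i+t\nu_i$ does not change which spanning trees of $W$ are minimum. Hence there is a constant $\kappa$ with
\[
\mu+t\kappa\le B_t(W)\le\mu S_t(W)\le\mu
\]
for all small $t$ of either sign. It follows that $\kappa=0$, $S_t(W)=1$, and $B_t(W)=\mu$. But $\Phi(p+t\xi)+\Phi(p-t\xi)>2\Phi(p)$ for $t\ne0$, because $\xi$ is not constant on $V$. This contradicts the choice of $p$.
\end{proof}

\begin{proof}[of Lemma~\ref{lem:polygon}]
Let $r$ be the common length in Lemma~\ref{lem:equilateral}, so that $B(W)=r(|W|-1)$. The corners of each region are mapped to an equilateral triangle of side $r$. For a vertex $v$ and a point $x$ of a region, let $\varphi_v(x)$ be the barycentric coordinate of $p(x)$ at $p(v)$ in this triangle if $v$ is a corner, and zero otherwise. The definitions agree on common boundaries, so $\varphi_v$ is continuous and piecewise linear.

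Along a path of unit speed, each $\varphi_v$ has derivative at most $1/(rh)$ in absolute value, because every altitude of these triangles is at least $rh$. At most three of the derivatives are nonzero, and they sum to zero. So their positive parts sum to at most $1/(rh)$. Direct $T$ away from one of its leaves. For every other $v\in W$, the function $\varphi_v$ rises from $0$ to $1$ along the directed path to $v$. Integrating the positive parts over $T$ gives $|W|-1\le S(W)/(rh)$. Thus $S(W)\ge hB(W)$, and the extremal pair is not bad, a contradiction.
\end{proof}

\begin{proof}[of Proposition~\ref{prop:lower}]
Let $T$ be a tree of length $L$ in $X$ that connects a finite set $P$. Choose three more points whose triangle contains $T$ in its interior and whose distance from $P$ exceeds the diameter of $P$. Triangulate $P$ together with these points. By adding edges of length zero and deleting superfluous leaves, make the points of $P$ exactly the leaves of $T$. Then perturb the other nodes, at a cost of at most $\eps$. We can arrange that they lie inside triangles, and that the edges of $T$ cross the triangulation transversally and meet its vertices only at leaves.

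Fix the triangle that contains some inner node of $T$, and let $N$ be the number of crossings. Consider all walks of at most $N$ steps in the dual graph that start at this triangle and never reverse a step. For each walk take a copy of its last triangle, and glue it to the copy for the walk that is one step shorter, along the edge just crossed. Each gluing attaches a triangle with one new vertex to a free side. So the result is a polygon $\Omega$, where $p$ maps each copy to its original.

The path in $T$ from the chosen node to any point determines a walk, and cancelling reversed steps selects a copy. This lifts $T$ to $\Omega$ with the same length. The leaves lift to a set $W$ of vertices that $p$ maps bijectively onto $P$, and $S(W)\le L+\eps$.

The map $p$ does not increase distances, and a step from $P$ to one of the three added points is longer than the diameter of $P$. So if $b(u,v)\le r$ for $u,v\in W$, then $p(u)$ and $p(v)$ are joined within $P$ by steps of length at most $r$. Hence $k_r(W)$ is at least the number of components of the graph on $P$ with all edges of length at most $r$. Integrating over $r$ gives $B(W)\ge\MST(P)$. By Lemma~\ref{lem:polygon}, $L+\eps\ge h\cdot\MST(P)$, and we let $\eps\to0$.
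\end{proof}

\end{document}
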